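\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Symmetric square $L$-functions of prime level]{Symmetric square $L$-functions of prime level: subconvexity via $GL(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a holomorphic newform $f$ of weight $\kappa$, prime level $p$ and trivial nebentypus we prove that
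$$L\left(\tfrac12,\Sym^2f\right)\ll_{\kappa,\ve}p^{\frac12-\frac1{2580}+\ve}.$$
The proof amplifies a period on $GL(4)\times GL(3)$. The saving comes from an elementary count in a finite matrix group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a holomorphic newform of weight $\kappa$, prime level $p$ and trivial nebentypus, with normalized Hecke eigenvalues $\lambda_f(n)$. The series
$$L(s,\Sym^2f)=(1-p^{-2s})\zeta(2s)\sum_{n=1}^\infty\frac{\lambda_f(n^2)}{n^s}$$
continues to an entire $L$-function of degree three and conductor $p^2$. Convexity therefore gives
$$L\left(\tfrac12,\Sym^2f\right)\ll p^{1/2+\ve}.$$
The second moment estimate of Iwaniec and Michel \cite{IM} leads to the same exponent, and the method of Soundararajan \cite{So} gains a power of $\log p$.

A power saving is the main theorem of Munshi's preprint \cite{Mu}. The argument there uses the Petersson formula as a delta symbol, followed by several summation formulae, the quadratic large sieve, Weil's bound and a shifted convolution problem. We use no result from it. (There is one step that we could not confirm. The root number of $\Sym^2g$, for $g$ of nebentypus $\psi$, is given there with the Gauss sums $g_\psi^2$, whereas the local parameters lead us to $g_\psi g_{\psi^2}$.) More recently Mitra \cite{Mi} obtained subconvexity for certain forms of level $p^2$ with non-quadratic nebentypus, where the conductor of the symmetric square does not drop.

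We give a short proof of the bound stated in \cite{Mu}, with an explicit exponent.

\begin{theorem}\label{main}
For $f$ as above and every $\ve>0$ we have
$$L\left(\tfrac12,\Sym^2f\right)\ll_{\kappa,\ve}p^{\frac12-\frac1{2580}+\ve}.$$
\end{theorem}

Oldforms of level $p$ come from finitely many forms of level one, so nothing needs to be proved for them.

We integrate the lift of $f$ to $GL(3)$ against an Eisenstein series on $GL(4)$, and amplify the latter in the manner of \cite{DFI,IS}. This framework is due to Nelson \cite{N1,N2} and Marshall \cite{Ma}, and was developed further by Hu and Nelson \cite{HN} and by Yang \cite{Ya}. We also borrow from \cite{N1,Ma} the use of a kernel supported near the identity, and from \cite{N1} the idea of exploiting the centre of the smaller group. Our last section uses the principle of Sarnak and Xue \cite{SX} and Gowers \cite{Go}, that a crude count bounds an operator norm when all relevant representations have large dimension.

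What we add is the analysis at $p$, where the drop in conductor puts the problem outside the scope of \cite{HN}. The Steinberg representation of $GL_3(\Q_p)$ pairs well with a vector fixed by the stabilizer of a plane in $\F_p^4$. That group has index about $p^4$, the square root of the conductor of $L(s,\Sym^2f)^4$. So Bessel's inequality already recovers convexity, and any gain from amplification suffices. We need no delta method, large sieve or estimate for exponential sums, and no division into ranges. The results that we quote are general ones, and the main ones are stated in the next section.

\section{The set up}\label{setup}

Implied constants may depend on $\kappa$ and $\ve$, the value of $\ve$ may change from line to line, and $p$ is large. Let $G=PGL_4$ and let $H=GL_3$, embedded by $h\mapsto\diag(h,1)$. Thus $H$ is the centralizer in $G$ of the matrix
$$a=\diag(0,0,0,1).$$
Put $[G]=G(\Q)\backslash G(\A)$, $[H]=H(\Q)\backslash H(\A)$ and $K_q=G(\Z_q)$. We write $N_G,N_H$ for the upper unipotent groups and $\delta_G,\delta_H$ for the modulus characters of the Borel subgroups. Groups of $\Z_q$-points have volume one. The standard character $\psi$ of $\A/\Q$ is evaluated on a unipotent matrix at the sum of the superdiagonal entries. Right translation is denoted by $R$, and $q^\lambda=\diag(q^{\lambda_1},q^{\lambda_2},\dots)$.

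\subsection*{Standard results}
(A) By Gelbart and Jacquet \cite{GJ}, $L(s,\Sym^2f)=L(s,\pi)$ for a self-dual cuspidal representation $\pi$ of $H(\A)$ with trivial central character. The component $\pi_p$ is the Steinberg representation, and $\pi_\infty$ is tempered and determined by $\kappa$. The other components are unramified, and tempered by Deligne \cite{De}. The convexity bound reads
\begin{equation}\label{convex}
\cL(s):=p^{s-1/2}L(\tfrac12+s,\pi)\ll p^\ve(1+|s|)^{2}\qquad(|\Re s|\le\tfrac12).
\end{equation}

(B) Let $\mu\in i\R^4$ with $\sum\mu_i=0$. Let $\Pi_\mu$ be the representation of $G(\A)$ unitarily induced from the characters $|\cdot|^{\mu_i}$, with the $L^2$-norm on the maximal compact subgroup, and let $\Phi_\mu$ be its spherical vector with $\Phi_\mu(1)=1$. The Eisenstein series $E(\Phi_\mu)$ has $\psi$-Whittaker function $z(\mu)\prod_vW_{\mu,v}$ \cite[Ch.~7]{Sh}. Here $W_{\mu,q}(1)=1$, the completed Jacquet function $W_{\mu,\infty}$ is non-zero and continuous in $\mu$, and $z(\mu)^{-1}$ is a constant times the product of the completed zeta values at $1+\mu_i-\mu_j$, $i<j$. Hence
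\begin{equation}\label{zmu}
|z(\mu)|\asymp\prod_{i<j}|\mu_i-\mu_j|\qquad(|\mu|\le1).
\end{equation}
If $\Psi$ is rapidly decreasing on $[G]$ and $\Phi'_\mu\in\Pi_\mu$ is a continuous family of $K$-finite vectors of norm $O(1)$, the spectral decomposition \cite[\S7]{Ar} gives
\begin{equation}\label{bessel}
\int\Bigl|\int_{[G]}\Psi\,E(\Phi'_\mu)\Bigr|^2\,|\mathrm d\mu|\ll\|\Psi\|^2.
\end{equation}

(C) A smooth Whittaker function of a tempered representation of $GL_n(\R)$ satisfies, in Iwasawa coordinates and for every $A>0$,
\begin{equation}\label{gauge}
W(ntk)\ll_{W,A}\delta^{1/2}(t)\prod_i(t_i/t_{i+1})^{-\ve}(1+t_i/t_{i+1})^{-A}
\end{equation}
\cite[Ch.~15]{Wa}. For $W_{\mu,\infty}$ this is uniform in $|\mu|\le1$ \cite{BHM}. For a tempered unramified representation of $GL_n(\Q_q)$ and dominant $\lambda$, the normalized spherical function at $q^\lambda$ is $O_\lambda(\delta^{1/2}(q^\lambda))$, and the double coset of $q^\lambda$ has Hecke eigenvalue $O_\lambda(\delta^{-1/2}(q^\lambda))$. Both bounds are uniform in $q$ \cite[Ch.~V]{Mac}.

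(D) For $W$ in the $\psi$-Whittaker model of $\Pi_{\mu,v}$ and $V$ in the $\bar\psi$-Whittaker model of $\pi_v$, put
$$Z(s,W,V)=\int_{N_H(\Q_v)\backslash H(\Q_v)}W(h)V(h)|\det h|^s\dd h.$$
For a prime $v=q$, the quotient $Z^\flat=Z/\prod_iL_q(\frac12+s+\mu_i,\pi)$ is a polynomial in $q^{\pm s}$. It equals $1$ for normalized spherical vectors. At $p$ we have
\begin{equation}\label{lfe}
Z^\flat(-s,\widetilde W,\widetilde V)=\epsilon\,p^{-8s}Z^\flat(s,W,V)
\end{equation}
with a constant $\epsilon\neq0$. Here $\widetilde W(g)=W(w_0\,{}^tg^{-1})$, with $w_0$ the long Weyl element, belongs to the contragredient, and likewise $\widetilde V$ \cite{JPSS}. At infinity, $Z(0,W,V)\ne0$ for some $K$-finite $W,V$ \cite{CPS}.

\subsection*{Planes and flags}
Let $\cP$ be the set of two-dimensional subspaces of $\F_p^4=\F_p^3\oplus\langle e_4\rangle$. Let $\cP^\circ$ consist of those which neither contain $e_4$ nor lie in $\F_p^3$. Then $|\cP|\asymp|\cP^\circ|\asymp p^4$. A plane $P\in\cP^\circ$ determines a flag $F_1\subset F_2\subset\F_p^3$, where $F_1=P\cap\F_p^3$ and $F_2$ is the projection of $P$. Each flag comes from $p-1$ planes, and $H(\F_p)$ is transitive on $\cP^\circ$.

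The plane $P_0=\langle e_1,e_2+e_4\rangle$ gives the standard flag. Let $J\subset K_p$ be its stabilizer, of volume $1/|\cP|$. The group $J\cap H(\Q_p)$ has volume $1/|\cP^\circ|$ and lies in the standard Iwahori subgroup $I$ of $H(\Z_p)$.

We call a function $v$ on $\cP$ \emph{harmonic} if it vanishes off $\cP^\circ$, depends only on the flag, and sums to zero over the flags with any given $F_1$ and over the flags with any given $F_2$. Put
$$\langle v,v'\rangle=\frac1{|\cP^\circ|}\sum_{P\in\cP}v(P)\overline{v'(P)},\qquad(\gamma v)(P)=v(\gamma^{-1}P).$$
The letters $x$ and $y$ will denote a column and a row with three entries, in $\F_p$ or in $\Z$. We write $\|v\|_x$ for the norm of the restriction of $v$ to the planes with $x\in F_2$, and $\|v\|_y$ for the norm of its restriction to those with $yF_1=0$. For a vector which is zero modulo $p$ this is just $\|v\|$.

\subsection*{The test vectors}
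There are $g_\infty\in G(\R)$ and a $K$-finite $V_\infty$ with $Z(0,R(g_\infty)W_{0,\infty},V_\infty)\ne0$. Otherwise we could differentiate in $g_\infty$, by \eqref{gauge}, and contradict (D), since $\Pi_{0,\infty}$ is irreducible. Let $\omega_\infty\ge0$ be a smooth bump function at $g_\infty$ and put
$$Z_\infty(s,\mu)=Z(s,R(\omega_\infty)W_{\mu,\infty},V_\infty).$$
We take its support so small that $Z_\infty(0,0)\ne0$ and, in the Euclidean norm,
\begin{equation}\label{near}
|gag^{-1}-a|\le\tfrac12\qquad\text{for }g\in(\operatorname{supp}\omega_\infty)(\operatorname{supp}\omega_\infty)^{-1}.
\end{equation}
These choices depend only on $\kappa$. By \eqref{gauge}, $Z_\infty$ is continuous in $\mu$, holomorphic in $\Re s>-\frac12$, and bounded on closed vertical strips there, uniformly for $|\mu|\le1$.

Let $\phi\in\pi$ be the cusp form with $\bar\psi$-Whittaker function $V=\prod_vV_v$. Here $V_q$ is spherical with $V_q(1)=1$ for $q\ne p$, and $V_p$ is $I$-invariant with $V_p(1)=p^{-1/2}$. For $h\in H(\R)$ define a function $v_h$ on $\cP$, supported on $\cP^\circ$, by
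$$v_h(kP_0)=\phi(hk)\qquad(k\in H(\Z_p)).$$
It is harmonic, because no parahoric subgroup larger than $I$ fixes a non-zero vector in the Steinberg representation.

Let $P_1=\langle e_2,e_4\rangle$, choose $k_1\in K_p$ with $k_1P_1=P_0$, and put
$$d=\diag(p,1,1,p^{-1}),\qquad\omega_p=|\cP|\,\1_J,\qquad\Phi'_\mu=p^{3/2}R(\omega_p)R(k_1d)\Phi_\mu.$$

\subsection*{The amplified period}
Let $2\le Q,T\le p^{1/10}$, and let $\mathcal Q$ be the set of primes in $[Q,2Q]$. For $\ell\in\mathcal Q$ let $\mathsf T_\ell$ be the characteristic function of $K_\ell\diag(\ell,1,1,1)K_\ell$, and set
$$\omega^{(\ell)}=\omega_\infty\otimes\omega_p\otimes\ell^{-3/2}\mathsf T_\ell\otimes\bigotimes_{q\ne p,\ell}\1_{K_q},\qquad\omega=\frac1{|\mathcal Q|}\sum_{\ell\in\mathcal Q}\omega^{(\ell)}.$$
Then $R(\omega)\Phi'_\mu=A(\mu)R(\omega_\infty)\Phi'_\mu$, where
\begin{equation}\label{amp}
A(\mu)=\frac1{|\mathcal Q|}\sum_{\ell\in\mathcal Q}\sum_i\ell^{-\mu_i}=4+O(|\mu|\log Q).
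\end{equation}
Fix a smooth non-increasing function $u_0$, equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. Put $u(h)=u_0(|\det h|/T)-u_0(T|\det h|)$ and
$$\Psi(g)=\int_{[H]}(u\phi)(h)\sum_{\gamma\in G(\Q)}\omega(h^{-1}\gamma g)\dd h.$$
The inner sum grows at most polynomially, and vanishes unless $g$ is at bounded distance from $h$ in $[G]$. So $\Psi$ inherits rapid decay from $u\phi$. Our period is
\begin{equation}\label{period}
\mathcal I(\mu)=\int_{[G]}\Psi\,E(\Phi'_\mu)=A(\mu)\int_{[H]}u\phi\cdot R(\omega_\infty)E(\Phi'_\mu).
\end{equation}
On the other hand, $\|\Psi\|^2$ is the average over $\ell,\ell'\in\mathcal Q$ of
\begin{equation}\label{geom}
\int_{[H]}\int_{[H]}(u\phi)(h)\overline{(u\phi)(h')}\sum_{\gamma\in G(\Q)}\Omega(h^{-1}\gamma h')\dd h\dd h'=\mathcal D+\mathcal O,
\end{equation}
where $\Omega(g)=\int\omega^{(\ell)}(gg')\omega^{(\ell')}(g')\dd g'$. The diagonal $\mathcal D$ collects the terms $\gamma\in H(\Q)$, and the off-diagonal $\mathcal O$ the rest.

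\section{A sketch of the proof}

Ignore for the moment the cut-off $u$ and the factor $z(\mu)$. Sections \ref{local} and \ref{unfold} show that $\mathcal I(\mu)$ is about $p^{-2}L(\frac12,\pi)^4$ for small $\mu$, and Section \ref{mass} shows that $\phi$ has norm $O(p^\ve)$. By \eqref{bessel} we need $\|\Psi\|$ to be smaller than a negative power of $p$.

The diagonal contributes $1/Q$, since $\mathsf T_\ell$ has size $\ell^{3/2}$ on $GL(4)$ and only $\ell$ on $GL(3)$. The off-diagonal consists of $Q^{O(1)}$ inner products $\langle v_h,\gamma v_{h'}\rangle$. The first vector is invariant under the centre of $H(\F_p)$, and the second under a conjugate of that torus. In Section \ref{finite} we show that such vectors are nearly orthogonal, unless $v_h$ concentrates on the flags incident to a certain rational vector. The Rankin--Selberg integral of Section \ref{mass} shows that these flags carry only about $1/p$ of the mass.

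\section{Evaluating the local integral}\label{local}

Write a permutation as the word $w(1)w(2)w(3)$, with length $l(w)$, and let $we_i=e_{w(i)}$. For $t=p^\nu\in H(\Q_p)$ put $r_i=\nu_i-\nu_{i+1}$, where $\nu_4=0$. Thus $\delta_H(t)=p^{-2r_1-2r_2}$. Call $tw$ \emph{admissible} if, for $i=1,2$, we have $r_i\ge0$ when $i$ precedes $i+1$ in $w$, and $r_i\ge-1$ otherwise. The next formula is known (see \cite{BK}), and we recall its proof.

\begin{lemma}\label{steinberg}
We have $V_p(tw)=p^{-1/2}\delta_H(t)(-p)^{-l(w)}$ if $tw$ is admissible, and $V_p(tw)=0$ otherwise.
\end{lemma}

\begin{proof}
Admissibility says that $\psi$ is trivial on $N_H\cap twI(tw)^{-1}$, which is necessary for non-vanishing. The Iwahori--Hecke algebra acts on $V_p$ by the sign character. This gives three relations.
\begin{itemize}
\item[(i)] $V_p(t)=\delta_H(t)V_p(1)$ if $r_1,r_2\ge0$.
\item[(ii)] $V_p$ is right invariant under $\diag(1,1,p)\cdot312$.
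\item[(iii)] $V_p(tws)=-V_p(tw)/p$ if $tw$ is admissible and $s$ is a simple reflection with $l(ws)>l(w)$.
\end{itemize}
The first two settle $w=123,312,231$. Then (iii) settles $132$ and $213$, and (ii) leads from $213$ to $321$.
\end{proof}

Let $W_p=p^{3/2}R(\omega_p)R(k_1d)W_{\mu,p}$, the local Whittaker function attached to $\Phi'_\mu$. For $k\in K_p$ the value $W_p(tk)$ depends only on $t$ and $P=kP_0$, and we denote it by $W_p(t,P)$. Let $t_0=\diag(p^{-2},p^{-1},p^{-1})$. In $G$ this is equal to $d^{-1}$.

\begin{lemma}\label{vector}
We have $\|\Phi'_\mu\|\ll1$ and $W_p(t_0,P_1)=p^{7/2}/(p+1)^2$.
\end{lemma}

\begin{proof}
Let $\mathbb E$ denote the average over the stabilizer $J_1$ of $P_1$ in $GL_4(\Z_p)$, which is defined by $p\mid j_{12},j_{14},j_{32},j_{34}$. Then
$$\|\Phi'_\mu\|^2=p^3\,\mathbb E\,\langle R(d^{-1}jd)\Phi_\mu,\Phi_\mu\rangle,\qquad W_p(t_0,P_1)=p^{3/2}\,\mathbb E\,W_{\mu,p}(d^{-1}jd).$$
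The matrix $d^{-1}jd$ is integral exactly when $p\mid j_{13},j_{24}$ and $p^2\mid j_{14}$. These conditions define a subgroup $J_2$ of index $p(p+1)^2$. For $j\notin J_2$ the matrix lies in the double coset of some $p^\lambda$, with $\lambda\neq0$ dominant, $\sum\lambda_i=0$ and $|\lambda_i|\le2$. Then $\lambda_1-\lambda_4\ge2$, so $\delta_G^{1/2}(p^\lambda)\le p^{-3}$. The first claim now follows from (C).

Suppose that $W_{\mu,p}(d^{-1}jd)\ne0$. Then $d^{-1}jd\in N_Gp^\lambda GL_4(\Z_p)$ with $\lambda$ dominant of sum zero. The last row is $(p^2j_{41},pj_{42},pj_{43},j_{44})$, so $\lambda_4\ge0$. Hence $\lambda=0$ and $j_{44}$ is a unit. The first column of the inverse matrix shows in the same way that $(j^{-1})_{11}$ is a unit, or equivalently that $j_{33}$ is.

Conversely, let $j_{33},j_{44}$ be units. We can move $j$ into $J_2$ by adding a multiple of row $3$ to row $1$, and multiples of row $4$ to rows $2$ and $1$. These operations have no superdiagonal entries, so $W_{\mu,p}(d^{-1}jd)=1$. The proportion of such $j$ is $(p/(p+1))^2$.
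\end{proof}

\begin{lemma}\label{zeta}
We have $Z^\flat(s,W_p,V_p)=c_p\,p^{4s}$ with $|c_p|\asymp p^{-2}$.
\end{lemma}

\begin{proof}
Every plane is $nP_S$, where $n\in N_G(\Z_p)$ and $P_S=\langle e_i:i\in S\rangle$ with $|S|=2$. Moreover
$$W_p(t,nP)=\psi(tnt^{-1})W_p(t,P)\qquad(n\in N_G(\Z_p)).$$
The elementary matrix with entry $c\in\Z_p$ in position $(i,i+1)$ fixes $P_S$ if $p\mid c$. It does so for all $c$ unless $i\notin S$ and $i+1\in S$. So $W_p(t,P_S)\ne0$ forces $r_i\ge-1$ for such exceptional $i$, and $r_i\ge0$ for the others. Two consecutive indices cannot both be exceptional. Therefore
$$|\det t|=p^{-r_1-2r_2-3r_3}\le p^4,$$
with equality only for $t=t_0$ and $P_S=P_1$.

Hence $Z^\flat(s,W_p,V_p)$ involves only powers $p^{js}$ with $j\le4$. The same holds for $\widetilde W_p$, which is also invariant under the stabilizer of a plane. By \eqref{lfe} only $j=4$ can occur. The reciprocal of the local $L$-factor is a polynomial in $p^{-s}$ with constant term one, so the coefficient is
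$$c_p=\delta_H(t_0)^{-1}\int_{H(\Z_p)}W_p(t_0,kP_0)V_p(t_0k)\dd k.$$

The planes that contribute are $\langle e_2+\alpha e_1,\ e_4+\beta e_3+\eta e_1\rangle$ with $\alpha,\beta,\eta\in\F_p$ and $(\beta,\eta)\ne(0,0)$. At such a plane the first factor is $\psi_p((\alpha+\beta)/p)W_p(t_0,P_1)$. The second is $\psi_p(-\alpha/p)V_p(t_0w)$, where $w=213$ if $\beta=0$ and $w=231$ otherwise. By Lemma \ref{steinberg}, $V_p(t_0w)$ equals $-p^{1/2}$ and $p^{-1/2}$ in these two cases. Thus
$$c_p=\frac{W_p(t_0,P_1)}{p^2|\cP^\circ|}\cdot p\Bigl(-(p-1)p^{1/2}+p^{1/2}\sum_{\beta\ne0}\psi_p(\beta/p)\Bigr)=-\frac{p^{1/2}W_p(t_0,P_1)}{|\cP^\circ|}.$$
It remains to insert Lemma \ref{vector}.
\end{proof}

\section{The period $\mathcal I(\mu)$: unfolding}\label{unfold}

\begin{proposition}\label{lower}
If $|\mu|\le1$ and the $\mu_i$ are distinct, then
$$\mathcal I(\mu)=p^2c_p\,A(\mu)z(\mu)\Bigl(Z_\infty(0,\mu)\prod_{i=1}^4\cL(\mu_i)+O(p^\ve T^{-1/2})\Bigr).$$
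\end{proposition}

\begin{proof}
Let $E=R(\omega_\infty)E(\Phi'_\mu)$, and let $W$ be its Whittaker function. We first check that the usual unfolding applies (compare \cite{IY}), that is,
\begin{equation}\label{unf}
\int_{[H]}E\,\phi\,u=\int_{N_H(\A)\backslash H(\A)}W\,V\,u.
\end{equation}
Let $H_1\subset H$ consist of the matrices with last row $(0,0,1)$. Fourier expansion along the last column of $N_G$ gives
$$E(h)=E_0(h)+\sum_{\gamma\in H_1(\Q)\backslash H(\Q)}E_1(\gamma h),$$
where $E_1$ is the coefficient of $\psi(n_{34})$. The constant term $E_0$ is a sum of Borel Eisenstein series on $H$. It is therefore orthogonal to cusp forms on each level set of $|\det|$, and contributes nothing. Unfold the remaining sum, insert $\phi(h)=\sum_{\gamma\in N_H(\Q)\backslash H_1(\Q)}V(\gamma h)$, and unfold again. This gives the integral of $E_1Vu$ over $N_H(\Q)\backslash H(\A)$, which is the right side of \eqref{unf}.

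To justify these steps, write $h=ntk$ and use the ideles $t_1/t_2$, $t_2/t_3$, $t_3$ as coordinates. The product $E_1V$ vanishes unless their finite parts lie in a compact set of finite adeles. It is bounded by fixed powers of their norms and inverse norms, times a rapidly decreasing function of their infinite parts. For the first two coordinates this is the usual gauge estimate for $V$. For $t_3$ it follows from the smoothness and uniform moderate growth of $E$, by partial integration. Since $u\ll_{T,c}|\det|^c$ for every $c>0$, the integral is dominated by convergent Tate integrals.

The function $U(s)=-\int u_0'(r)r^{-s}\dd r$ is entire, decays rapidly in vertical strips, and has $U(0)=1$. Mellin inversion gives
$$u(h)=\frac1{2\pi i}\int_{(c)}\frac{T^s-T^{-s}}{s}\,U(s)|\det h|^s\dd s.$$
Take $c$ large. From \eqref{period}, \eqref{unf}, (B), (D) and Lemma \ref{zeta} we get
$$\mathcal I(\mu)=\frac{p^2c_p\,A(\mu)z(\mu)}{2\pi i}\int_{(c)}\frac{T^s-T^{-s}}{s}\,U(s)Z_\infty(s,\mu)\prod_i\cL(s+\mu_i)\dd s.$$
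Move the part with $T^{-s}$ to $\Re s=\frac12$, and the part with $T^s$ to $\Re s=-\frac12+\ve$. The pole at zero gives the main term, and \eqref{convex} bounds the two integrals.
\end{proof}

\section{Bounding the mass of $\phi$}\label{mass}

Let $\mathcal F$ be a fundamental domain for $GL_3(\Z)\backslash H(\R)$, so that $\mathcal F\times H(\widehat\Z)$ is one for $[H]$. Put $\hat h=|\det h|^{-1/3}h$ and $\sigma=1+\ve$. With sums over non-zero integral columns and rows, define
\begin{align*}
\Theta(h)&=\sum_x|\hat h^{-1}x|^{-3\sigma}+\sum_y|y\hat h|^{-3\sigma},\\
B(h)&=\sum_x|\hat h^{-1}x|^{-3\sigma}\|v_h\|_x^2+\sum_y|y\hat h|^{-3\sigma}\|v_h\|_y^2.
\end{align*}
Minkowski's theorem gives $\Theta\gg1$.

\begin{lemma}\label{masslemma}
We have
$$\int_{\mathcal F}u(h)\Theta(h)\|v_h\|^2\dd h\ll p^\ve,\qquad\int_{\mathcal F}u(h)B(h)\dd h\ll p^{-1+\ve}.$$
In particular $\|u\phi\|^2\ll p^\ve$ on $[H]$.
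\end{lemma}

\begin{proof}
It suffices to treat the sums over $y$. The sums over $x$ are the corresponding sums for the form $\phi({}^th^{-1}w_0)$, with $w_0$ placed at $p$, whose Whittaker function has the same description at all finite places. We may also take $y$ primitive. Indeed $\|v\|_{ny}=\|v\|_y$ for $p\nmid n$, and the multiples with $p\mid n$ contribute to the second integral at most $p^{-3}$ times the first. Integration over the centre $\A^\times$ costs a factor $O(\log T)$.

For $h\in H(\A)$ put
$$F(h)=\chi(h_p)\,|\det h|^\sigma\prod_v\|(0,0,1)h_v\|_v^{-3\sigma},$$
with the Euclidean norm at infinity and the maximum norm elsewhere. For the first integral take $\chi=1$. For the second, let $\chi$ be the indicator of $|h_{31}|_p<\|(0,0,1)h\|_p$. The sum over primitive $\pm y$ is then the Eisenstein series formed from $F$. Rankin--Selberg unfolding turns its integral against $|\phi|^2$ into
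$$\int_{\A^\times N_H(\A)\backslash H(\A)}|V(h)|^2F(h)\dd h.$$
This is a product of local integrals. The one at infinity is $O(1)$ by \eqref{gauge}. For $q\ne p$ the local integral is $(1-q^{-3\sigma})L_q(\sigma,\pi\times\pi)\le(1-q^{-\sigma})^{-9}$, by temperedness.

At $p$ the cell $IwI=N_H(\Z_p)wI$ has volume $\asymp p^{l(w)-3}$. By Lemma \ref{steinberg} an admissible $tw$ contributes
$$\ll p^{-4-l(w)-(2+\sigma)r_1-(2+2\sigma)r_2}.$$
The sum over $r_1,r_2$ is $O(p^{3\sigma-3})$ for $w=321$, and $O(p^{2\sigma-3})$ for every other $w$. The second choice of $\chi$ vanishes on the cell of $321$. Both bounds follow.
\end{proof}

\section{The diagonal $\mathcal D$}

\begin{proposition}\label{diag}
We have $\mathcal D\ll p^\ve$ if $\ell=\ell'$, and $\mathcal D\ll p^\ve/Q$ otherwise.
\end{proposition}

\begin{proof}
Unfolding the sum over $H(\Q)$ gives
$$\mathcal D=\int_{[H]}(u\phi)(h)\int_{H(\A)}\Omega(h')\overline{(u\phi)(hh')}\dd h'\dd h.$$
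On $H(\R)$ the function $\Omega_\infty$ has integral $O(1)$. The restriction of $\Omega_p=\omega_p$ acts on $u\phi$ by the scalar $|\cP|/|\cP^\circ|\ll1$.

A double coset of dominant type $\lambda$ in $H(\Q_\ell)$ multiplies $\phi$ by $O_\lambda(\ell^{\lambda_1-\lambda_3})$, by (C). It also rescales the determinant in $u$ by a constant. This does not change $\|u\phi\|$, as $\phi$ is invariant under the centre.

The restriction of $\mathsf T_\ell$ to $H$ consists of the types $(1,0,0)$ and $(-1,-1,-1)$, so it costs a factor $O(\ell)$. The same is true of its adjoint. For $\ell\ne\ell'$ Cauchy's inequality now gives $\mathcal D\ll(\ell\ell')^{-1/2}\|u\phi\|^2$.

For $\ell=\ell'$ the component of $\Omega$ at $\ell$ is
$$\ell^{-3}\bigl((\ell^3+\ell^2+\ell+1)\1_{K_\ell}+\1_{K_\ell\diag(\ell,1,1,\ell^{-1})K_\ell}\bigr).$$
The last double coset restricts to the types $(1,0,-1)$, $(2,1,1)$ and $(-1,-1,-2)$. Hence $\mathcal D\ll\|u\phi\|^2$. We conclude by Lemma \ref{masslemma}.
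\end{proof}

\section{The off-diagonal $\mathcal O$: final bound}

\begin{proposition}\label{off}
We have $\mathcal O\ll Q^{17}T^2p^{-1/6+\ve}$.
\end{proposition}

\begin{proof}
Let $\Omega'\ge0$ be obtained from $\Omega$ on replacing the component at $p$ by $\1_{K_p}$. Consider the measure
$$\mathrm dm=u(h)u(h')\Omega'(h^{-1}\gamma h')\dd h\dd h'$$
on triples with $h,h'\in\mathcal F$, $\gamma\in G(\Q)$ and $\gamma\notin H(\Q)$. For $k,k'\in H(\Z_p)$, the condition $k^{-1}\gamma k'\in J$ says that $\gamma\in K_p$ and $\gamma k'P_0=kP_0$. Integrating over $k,k'$ in \eqref{geom}, we find
$$\mathcal O=\frac{|\cP|}{|\cP^\circ|}\int\langle v_h,\gamma v_{h'}\rangle\dd m.$$

The coset $\gamma H(\Q)$ is determined by $b=\gamma a\gamma^{-1}$. Put $D=\ell\ell'$. On the support of $m$ the matrix
$$Db=\begin{pmatrix}*&x\\y&\tau\end{pmatrix}$$
is integral. Since $T^{-1}\le|\det h|\le2T$, we get from \eqref{near}, applied to $h^{-1}\gamma h'$, that
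\begin{equation}\label{ranges}
D/2\le\tau\le3D/2,\qquad|\hat h^{-1}x|,\ |y\hat h|\le Y:=2DT^{1/3}.
\end{equation}
In particular $p\nmid\tau$. As $b$ has rank one and trace one, it is determined by $(x,y,\tau)$, and $x=y=0$ would give $b=a$, which is excluded. Proposition \ref{bilinear} of the next section yields
$$\langle v_h,\gamma v_{h'}\rangle\ll\bigl(\vartheta+p^{-1/6}\|v_h\|\bigr)\|v_{h'}\|,\qquad\vartheta=\min(\|v_h\|_x,\|v_h\|_y).$$

Fix $h$ and $b$. The total mass of the remaining variables is at most
$$\int_{H(\A)}\Omega'(h^{-1}\gamma h')\dd h'\ll Q^3.$$
To see this, note that $\Omega_\infty$ has integral $O(1)$ over any coset of $H(\R)$. At a prime $q$, each coset of $K_q$ meets $\gamma H(\Q_q)$ in measure $0$ or $1$. So the finite places contribute at most the integral of the finite part of $\Omega'$ over $G$, which is $O(D^{3/2})$.

Next we count the $b$. The lattices $\hat h^{-1}\Z^3$ and $\Z^3\hat h$ are unimodular and dual to each other. Let $\nu_i$ and $\nu_i^*$ be their successive minima. Then $\nu_1\nu_2\nu_3\asymp1$ and $\nu_1\nu_2\asymp\nu_1^*$. The number of $x$ in \eqref{ranges} is therefore
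$$\ll\prod_i(1+Y/\nu_i)\ll Y^3(1+1/\nu_1+1/\nu_1^*)\ll Y^3\Theta(h)^{1/3},$$
and the same bound holds for $y$. By Lemma \ref{masslemma},
\begin{equation}\label{first}
\int\|v_h\|^2\dd m\ll Q^3DY^6\int_{\mathcal F}u\,\Theta^{2/3}\|v_h\|^2\dd h\ll Q^3DY^6p^\ve.
\end{equation}
Exchanging $(h,\ell)$ with $(h',\ell')$ and inverting $\gamma$ gives the same bound for $v_{h'}$.

Let $S(h)$ be the sum of $\|v_h\|_x^2$ and $\|v_h\|_y^2$ over the non-zero $x$ and $y$ in \eqref{ranges}. We have both $S\le Y^{3\sigma}B$ and $S\ll Y^3\Theta^{1/3}\|v_h\|^2$. Since $x$ and $y$ are not both zero, the geometric mean of these bounds gives
$$\sum_b\vartheta^2\ll DY^3\Theta^{1/3}S\ll p^\ve DY^6B^{1/2}\Theta^{1/2}\|v_h\|.$$
Cauchy's inequality and Lemma \ref{masslemma} lead to
\begin{equation}\label{second}
\int\vartheta^2\dd m\ll Q^3DY^6p^{-1/2+\ve}.
\end{equation}
By \eqref{first}, \eqref{second} and Cauchy's inequality, $\mathcal O\ll Q^3DY^6p^\ve(p^{-1/4}+p^{-1/6})$. Finally $Q^3DY^6\ll Q^{17}T^2$.
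\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\Delta=p^{1/2580}$, $Q=\Delta^{23}$ and $T=\Delta^8$. Propositions \ref{diag} and \ref{off} give
$$\|\Psi\|^2\ll p^\ve\bigl(Q^{-1}+Q^{17}T^2p^{-1/6}\bigr)\ll p^\ve\Delta^{-23}.$$
The $\mu$ with $|\mu|\le1/\Delta$ and $|\mu_i-\mu_j|\ge1/(10\Delta)$ for all $i\ne j$ form a set of measure $\asymp\Delta^{-3}$. By \eqref{bessel} and Lemma \ref{vector}, one of them satisfies $\mathcal I(\mu)\ll p^\ve\Delta^{-10}$.

For this $\mu$ we have $|z(\mu)|\asymp\Delta^{-6}$ by \eqref{zmu}. The numbers $p^2c_p$, $A(\mu)$ and $Z_\infty(0,\mu)$ have absolute value $\asymp1$, by Lemma \ref{zeta}, by \eqref{amp} and by continuity. Proposition \ref{lower} now shows that
$$\prod_{i=1}^4|\cL(\mu_i)|\ll p^\ve\bigl(\Delta^{-4}+T^{-1/2}\bigr)\ll p^\ve\Delta^{-4}.$$
So $\cL(\mu_i)\ll p^\ve/\Delta$ for some $i$. By \eqref{convex} and Cauchy's formula, $\cL'\ll p^\ve$ on the segment from $0$ to $\mu_i$. Hence $\cL(0)\ll p^\ve/\Delta$, which is the theorem.
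\end{proof}

\section{A bilinear problem over $\F_p$}\label{finite}

It remains to prove the estimate used in the last section. No automorphic forms are involved.

\begin{proposition}\label{bilinear}
Let $\gamma\in GL_4(\F_p)$, and suppose that $b=\gamma a\gamma^{-1}=\left(\begin{smallmatrix}*&x\\y&\tau\end{smallmatrix}\right)$ has $\tau\ne0$. For harmonic $v,v'$ we have
$$\langle v,\gamma v'\rangle\ll\bigl(\min(\|v\|_x,\|v\|_y)+p^{-1/6}\|v\|\bigr)\|v'\|$$
with an absolute implied constant.
\end{proposition}

The map $P\mapsto P^\perp$ preserves $\cP^\circ$ and sends the flag $(F_1,F_2)$ to $(F_2^\perp,F_1^\perp)$, so it preserves harmonicity. It replaces $\gamma$ by ${}^t\gamma^{-1}$ and $b$ by ${}^tb$, and exchanges the roles of $x$ and $y$. Thus it is enough to prove the bound with $\|v\|_x$. This is trivial for $x=0$, so let $x\ne0$.

Put $n=ba-\tau a=\left(\begin{smallmatrix}0&x\\0&0\end{smallmatrix}\right)$, and consider the groups
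$$C=\{1+\alpha a:\alpha\ne-1\},\qquad C'=\{1+\beta b:\beta\ne-1\},\qquad X=\{1+tn:t\in\F_p\}.$$
Let $\mathsf A_C,\mathsf A_{C'},\mathsf A_X$ be the averages over them. In a unitary representation these are orthogonal projections. The vector $v$ is fixed by $C$, and $\gamma v'$ by $C'$. Conjugation by $C$ is transitive on the non-trivial elements of $X$, and also on its non-trivial characters.

\begin{lemma}\label{avg}
We have $\|\mathsf A_Xv\|\le2\|v\|_x$.
\end{lemma}

\begin{proof}
Let $v''$ be the restriction of $v$ to the planes in $\cP^\circ$ with $x\notin F_2$, so that $\|v-v''\|=\|v\|_x$. Such a plane is $F_1+\langle e_4+\xi\rangle$, and $1+tn$ takes it to $F_1+\langle e_4+\xi+tx\rangle$. As $t$ varies, $F_1$ is fixed and $F_2$ runs over all its $p+1$ possible values except $F_1+\langle x\rangle$. So $\mathsf A_Xv''$ is supported on the same set of planes, and by harmonicity it equals $-v(F_1,F_1+\langle x\rangle)/p$ there. Hence $\|\mathsf A_Xv''\|^2\le\|v\|_x^2/p$.
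\end{proof}

\begin{lemma}\label{count}
If $y\ne0$, the equation
$$(1+\alpha_1a)(1+\beta b)(1+\alpha_2a)=(1+\beta_1b)(1+\alpha a)(1+\beta_2b)$$
has at most $8p^2$ solutions in $\F_p^6$.
\end{lemma}

\begin{proof}
The rank one idempotents $a,b$ satisfy $aba=\tau a$ and $bab=\tau b$. They have different images since $x\ne0$, and different kernels since $y\ne0$. As $\tau\ne0$, the matrices $a,b,ab,ba$ are non-zero multiples of the four products of two independent columns with two independent rows. So they are linearly independent. Comparing coefficients gives
\begin{gather*}
\alpha=\alpha_1+\alpha_2+\alpha_1\alpha_2(1+\tau\beta),\qquad\beta=\beta_1+\beta_2+\beta_1\beta_2(1+\tau\alpha),\\
\alpha_1\beta=\alpha\beta_2,\qquad\alpha_2\beta=\alpha\beta_1.
\end{gather*}

Suppose $\alpha\ne0$. Then $(\alpha_1,\alpha_2,\beta)$ determines the solution. Multiply the first equation by $\alpha\beta$ and the second by $\alpha^2$, and subtract, using the last two. This gives
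$$\alpha_1\alpha_2\beta(\alpha-\beta)=0.$$
After substituting for $\alpha$, the left side is a non-zero polynomial of degree six in $\alpha_1,\alpha_2,\beta$. It has at most $6p^2$ zeros.

Suppose $\alpha=0$. If $\beta\ne0$, then $\alpha_1=\alpha_2=0$ and $(\beta_1,\beta_2)$ determines $\beta$. If $\beta=0$, then $(1+\alpha_1)(1+\alpha_2)=(1+\beta_1)(1+\beta_2)=1$. Each case gives at most $p^2$ solutions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bilinear}]
First let $y=0$. Since $b$ has rank one and trace one, $b=a+n=(1+n)a(1+n)^{-1}$. So $\gamma v'=(1+n)v^*$, where $v^*$ is fixed by $C$ and $\|v^*\|=\|v'\|$. Conjugating by $C$, we obtain
$$\langle v,\gamma v'\rangle=\frac1{p-1}\sum_{t\ne0}\langle v,(1+tn)v^*\rangle=\frac{p\langle\mathsf A_Xv,v^*\rangle-\langle v,v^*\rangle}{p-1}.$$
Lemma \ref{avg} settles this case.

Now let $y\ne0$. The span of $a,b,ab,ba$ is closed under multiplication. Hence the invertible matrices $g$ with $g-1$ in this span form a group $M$. It has order at most $p^4$ and contains $C,C',X$. In any irreducible unitary representation $\rho$ of $M$,
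$$\tr\rho\bigl((\mathsf A_C\mathsf A_{C'})^3\bigr)=\tr\rho\bigl((\mathsf A_C\mathsf A_{C'}\mathsf A_C)^3\bigr)\ge\|\rho(\mathsf A_C\mathsf A_{C'})\|^6.$$
Multiply by $\dim\rho$ and sum over $\rho$. The left side becomes the trace in the regular representation. This is $|M|(p-1)^{-6}$ times the number of solutions of $c_1c_1'c_2c_2'c_3c_3'=1$ with $c_i\in C$ and $c_i'\in C'$. By Lemma \ref{count},
$$\sum_\rho\dim\rho\;\|\rho(\mathsf A_C\mathsf A_{C'})\|^6\le\frac{8p^6}{(p-1)^6}\ll1.$$
If $X$ acts non-trivially in $\rho$, then all its $p-1$ non-trivial characters occur. So $\dim\rho\ge p-1$ and $\|\rho(\mathsf A_C\mathsf A_{C'})\|\ll p^{-1/6}$.

Decompose the functions on $\cP$ under $M$, and write $v=v_0+v_1$, where $v_0$ is the component in the irreducible representations on which $X$ is trivial. Then $\|v_0\|\le\|\mathsf A_Xv\|\le2\|v\|_x$. The vector $v_1$ is fixed by $C$, so
$$|\langle v_1,\gamma v'\rangle|=|\langle\mathsf A_{C'}\mathsf A_Cv_1,\gamma v'\rangle|\ll p^{-1/6}\|v\|\|v'\|.$$
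Adding the two contributions proves the proposition.
\end{proof}

\end{document}
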